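\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\J{\mathbb{J}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cT{\mathcal{T}}
\def\cW{\mathcal{W}}
\def\bx{\mathsf{B}}
\def\rmi{\mathrm{i}}
\def\dd{\,\mathrm{d}}
\def\one{\mathbf{1}}
\def\norm#1{\left\|#1\right\|}
\def\ip#1#2{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Gaussian Wave Packets beyond the Ehrenfest Time]{Classical Transport of Gaussian Wave Packets\\beyond the Ehrenfest Time for Almost Every Potential}
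\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that, for almost every smooth confining potential, the expectation values of an evolving Gaussian wave packet are given by classical transport of its Wigner function up to an arbitrarily large multiple of the Ehrenfest time.
  The error tends to zero in mean square over the center of the packet.
  The potential stays fixed as $\hbar \to 0$, there is no environment, and the classical flow may be regular, chaotic, or mixed.
  The proof shows that the flow does not bring the finest oscillations of an evolved observable back to the scale of the wave packet.
  As a consequence, typical packets in the regular part of the phase space follow their trajectories on this time scale, whereas those in a chaotic sea with the Kolmogorov property equidistribute.
\end{abstract}

\maketitle

\section{Introduction}
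\subsection{Background}
Consider the Hamiltonian $H(q,p) = |p|^{2}/2 + V(q)$ on $\R^{2d}$, its flow $\varphi_{t}$, and the propagator $U(t)$ of the Schr\"odinger equation
\begin{equation*}
  \rmi\hbar\,\partial_{t}\psi = -\frac{\hbar^{2}}{2}\Delta\psi + V\psi.
\end{equation*}
Given $z = (q,p)$ and a matrix $\mathcal{C} = \mathcal{A} + \rmi\mathcal{B}$ in the Siegel upper half space $\mathbb{H}_{d}$ (so $\mathcal{A}$, $\mathcal{B}$ are real symmetric and $\mathcal{B} > 0$), the Gaussian wave packet and its Wigner function are
\begin{gather*}
  \psi_{z}(x) = \left(\frac{\det\mathcal{B}}{(\pi\hbar)^{d}}\right)^{1/4} \exp\left\{\frac{\rmi}{\hbar}\left[\frac{1}{2}(x-q)^{T}\mathcal{C}(x-q) + p\cdot(x-q)\right]\right\},
  \\
  \cW_{z}(\zeta) = \frac{1}{(\pi\hbar)^{d}}\exp\left[-\frac{1}{\hbar}(\zeta-z)^{T}\sigma(\mathcal{C})^{-1}(\zeta-z)\right].
\end{gather*}
Here $\sigma(\mathcal{C})$ is a positive-definite symplectic matrix, which Ohsawa and Tronci~\cite{OhTr} identified as the momentum map of the action of the symplectic group on $\mathbb{H}_{d}$.

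The quantities of interest in applications are the expectation values
\begin{equation*}
  \langle a\rangle_{z}(t) = \ip{U(t)\psi_{z}}{\Op(a)U(t)\psi_{z}},
\end{equation*}
where $\Op$ is the Weyl quantization.
There are two standard ways to approximate them.
One keeps the state Gaussian and evolves $(z,\mathcal{C})$ by ordinary differential equations~\cite{He,Ha,LaLu}.
The other transports the Wigner function along the flow:
\begin{equation}
  \label{eq:IVR}
  \langle a\rangle^{\rm cl}_{z}(t) = \int_{\R^{2d}} a(\varphi_{t}\zeta)\,\cW_{z}(\zeta)\dd\zeta.
\end{equation}
This is the Egorov method, or linearized initial value representation~\cite{Mi,LaRo}.
It serves in \cite{OhTr} as the reference against which the Hamiltonian Gaussian dynamics is tested numerically.
On bounded time intervals both approximations are now well understood; the error estimate left open in \cite{OhTr} was supplied by Ohsawa~\cite{Oh}, and Burkhard et al.~\cite{BDHL} obtained the order $\hbar^{2}$ for the variational Gaussian dynamics.

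\subsection{Motivation}
For long times, the general estimates for wave packets~\cite{CoRo,HaJo} and for observables~\cite{BGP,BoRo} stop at $c\log(1/\hbar)$, where $c$ is limited by the expansion rate of the flow.
This is the scale of the Ehrenfest time, at which a packet in a chaotic region reaches macroscopic size.
No single Gaussian can describe it afterwards, but \eqref{eq:IVR} still makes sense.
Does it remain correct?

This has long been debated.
Habib, Shizume, and Zurek~\cite{HSZ} found numerically that quantum and classical expectation values separate at the Ehrenfest time unless decoherence is added.
Ballentine, Emerson, and their collaborators~\cite{BYZ,Em} argued that closed systems follow classical ensembles for much longer; see \cite{HRR2} for a recent account.
Closed systems can certainly fail to do so.
Quantized cat maps with short periods rebuild a wave packet after a logarithmic time~\cite{BoDB,FNDB}, and Hern\'andez, Ranard, and Riedel~\cite{HRR2} constructed a time-dependent Hamiltonian that magnifies interference fringes to macroscopic size.

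The positive results that we know of in this direction rely on an environment or on hyperbolicity.
Sufficiently strong decoherence gives the correspondence far beyond the Ehrenfest time~\cite{HRR1,GaZw,Sm}.
For closed systems, Schubert~\cite{Sc} treated Lagrangian states in negative curvature, and Taboada~\cite{Ta} describes coherent states up to the Ehrenfest time near a normally hyperbolic set.
Closest in spirit to this paper are the works of Eswarathasan and Rivi\`ere~\cite{EsRi,Ri} and of Ingremeau and Vogel~\cite{InVo}, who add an $\hbar$-dependent random perturbation to the Laplacian of a negatively curved manifold.
None of these covers a fixed Schr\"odinger operator whose phase space is divided between regular and chaotic motion.

\subsection{Main Results and Outline}
The main result, Theorem~\ref{thm:main}, answers the question affirmatively for almost every potential.
Let $d \ge 2$, let $V_{0}$ be any smooth confining potential whose derivatives of order at least two are bounded, and let $V = V_{0} + W_{\omega}$, where $W_{\omega}$ is the random Schwartz function~\eqref{eq:W}, which does not depend on $\hbar$.
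Then, almost surely,
\begin{equation}
  \label{eq:main}
  \lim_{\hbar\to0}\ \sup_{|t| \le T\log(1/\hbar)} \int_{K} \left|\langle a\rangle_{z}(t) - \langle a\rangle^{\rm cl}_{z}(t)\right|^{2}\dd z = 0
\end{equation}
for \emph{every} $T > 0$, every $a \in L^{2}(\R^{2d})$, every $\mathcal{C} \in \mathbb{H}_{d}$, and every compact set $K$.
Corollary~\ref{cor:dichotomy} spells out what this means for regular and for chaotic centers.

The idea is as follows.
A Gaussian wave packet sees the symbol of the evolved observable only at frequencies up to about $\hbar^{-1/2}$, whereas quantum corrections become significant at about $\hbar^{-2/3}$.
An error therefore requires the flow to turn high frequencies back into low ones, which we call \emph{refocusing}.
The directions that refocus at a point $z$ are determined by the past of $z$, while the symbol near $z$ is determined by its future.
If the trajectory does not return to a small ball that it has just crossed, then the potential in that ball moves these directions but not the symbol, and so the two are rarely aligned.
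The difficulty is that non-return is needed for the \emph{quantum} evolution, beyond the Ehrenfest time.
We deduce it from the correspondence at earlier times, and close the argument by induction.

Three ingredients have well-known relatives.
Randomness is used to avoid contracting directions in the theory of Lyapunov exponents~\cite{BXY}; potentials are used to control linearized return maps in \cite{RiRu}; and removing a few random variables to gain independence is the cavity method of disordered systems.

Section~\ref{sec:review} sets up the problem, and Section~\ref{sec:recurrence} shows that chaotic trajectories rarely return.
Section~\ref{sec:refocusing} estimates the refocusing.
Section~\ref{sec:main} proves the main result, and Section~\ref{sec:consequences} gives its consequences.

\section{Wigner Dynamics and Gaussian Wave Packets}
\label{sec:review}
This section defines the potentials and collects the semiclassical estimates that we need.

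\subsection{The Potentials}
Throughout, $d \ge 2$ and $V_{0}\colon \R^{d} \to \R$ is smooth, tends to $+\infty$ at infinity, and has bounded derivatives of every order $\ge 2$.
Fix a smooth function $\chi$ on $\R^{d}$ that is positive for $|x| < 2d$ and zero elsewhere; it may be as small as we like.
Fix also a Euclidean norm on the space of real polynomials of degree at most four on $\R^{d}$, and let $\omega_{n,\alpha}$, for $n \ge 1$ and $\alpha \in \Z^{d}$, be independent and uniformly distributed in its unit ball.
We set $V = V_{0} + W_{\omega}$ with
\begin{equation}
  \label{eq:W}
  W_{\omega}(x) = \sum_{n\ge1}\sum_{\alpha\in\Z^{d}} \sigma_{n,\alpha}\,(\chi\,\omega_{n,\alpha})(2^{n}x - \alpha),
  \qquad
  \sigma_{n,\alpha} = 2^{-n^{2}}e^{-|2^{-n}\alpha|^{2}}.
\end{equation}
The series converges in the Schwartz space, uniformly in $\omega$.
In particular, $K_{E} = \{H \le E\}$ lies in a ball $\{|z| \le R_{E}\}$ that does not depend on $\omega$.

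We write $\norm{\,\cdot\,}$ for $L^{2}$ norms and operator norms, and $|Y|$ for the Lebesgue measure of a set $Y$.
The positive constants $C$ and $c$ do not depend on $\hbar$, nor on $\omega$ except in Section~\ref{sec:recurrence}; those in factors $e^{C|t|}$ depend only on $V_{0}$, $\chi$, and $d$.
We denote by $X$ the Hamiltonian vector field, by $\J$ the standard symplectic matrix, and by $\iota(q,p) = (q,-p)$ the time reversal.
The orbit of $z$ is written $\varphi_{s}z = (q(s),p(s))$.

\subsection{Quantum and Classical Evolution of Symbols}
For $u \in L^{2}(\R^{2d})$, define $\cE_{t}u$ and $\cL_{t}u$ by
\begin{equation*}
  \Op(\cE_{t}u) = U(-t)\Op(u)U(t),
  \qquad
  \cL_{t}u = u \circ \varphi_{t}.
\end{equation*}
Both are unitary groups on $L^{2}(\R^{2d})$, and composition with $\iota$ conjugates each of them to its inverse.
Since $\cW_{0}$ is even,
\begin{equation}
  \label{eq:difference}
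  \langle a\rangle_{z}(t) - \langle a\rangle^{\rm cl}_{z}(t) = \bigl(\cW_{0} * (\cE_{t} - \cL_{t})a\bigr)(z).
\end{equation}
Let $g_{z}$ be the wave packet $\psi_{z}$ with $\mathcal{C} = \rmi I_{d}$.
The following estimates are standard; Appendix~\ref{app:standard} recalls their proofs.

\begin{lemma}
  \label{lem:standard}
  The derivatives of $\varphi_{t}$ of orders one to three are bounded by $Ce^{C|t|}$, and so are the norms of $\cE_{t}$ and $\cL_{t}$ on the Sobolev spaces $H^{j}$, $j \le 3$.
  Moreover,
  \begin{gather}
    \label{eq:Egorov}
    \norm{(\cE_{t} - \cL_{t})u} + \hbar\norm{\partial_{\hbar}\cE_{t}u} \le C\hbar^{2}e^{C|t|}\norm{u}_{H^{3}},
    \\
    \label{eq:moment}
    \bigl\| |x - q(t)|^{2d+6}\,U(t)g_{z} \bigr\| \le Ce^{C|t|}\hbar^{d+3}.
  \end{gather}
\end{lemma}

\subsection{Gaussian Wave Packets as Local Probes}
Let $G_{\ell}$ be the convolution with $(\pi\ell^{2})^{-d}e^{-|z|^{2}/\ell^{2}}$ on $\R^{2d}$, and let $Y^{+}$ be the $\hbar^{1/4}$-neighborhood of a set $Y$.
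We always have $\ell \le \hbar^{2/5}$, so that the kernel of $G_{\ell}$ has mass $O(\hbar^{\infty})$ outside the ball of radius $\hbar^{1/4}$.
Recall (see, e.g., \cite{Fo}) that $\ip{g_{z}}{\Op(u)g_{z}} = G_{\sqrt{\hbar}}u(z)$, and that the operators
\begin{equation*}
  \Pi_{Y} = \frac{1}{(2\pi\hbar)^{d}}\int_{Y} |g_{y}\rangle\langle g_{y}|\dd y = \Op\bigl(G_{\sqrt{\hbar}}\one_{Y}\bigr)
\end{equation*}
satisfy $0 \le \Pi_{Y} \le \Pi_{\R^{2d}} = 1$.
The probability measure $Y \mapsto \ip{\psi}{\Pi_{Y}\psi}$ is the Husimi measure of a unit vector $\psi$.

We also need to control a symbol at a resolution finer than $\sqrt{\hbar}$.

\begin{lemma}
  \label{lem:local}
  Let $a \in L^{2}$ and $A = \Op(a)$.
  Let $U$, $U'$ be unitary operators, $u$, $u'$ the symbols of $U^{*}AU$, $U'^{*}AU'$, and $\rho(z) = \norm{(U - U')g_{z}}$.
  Then, for $\ell = \hbar^{3/5}$ and any measurable set $Y$,
  \begin{align*}
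    \norm{G_{\ell}u}_{L^{2}(Y)} &\le \norm{A}\,|Y^{+}|^{1/2} + C\hbar^{3/20}\norm{a},
    \\
    \norm{G_{\ell}(u - u')}_{L^{2}(Y)} &\le 2\norm{A}\norm{\rho}_{L^{2}(Y^{+})} + C\hbar^{3/20}\norm{a}.
  \end{align*}
\end{lemma}

\begin{proof}
  Set $\cT f(x,y) = (2\pi\hbar)^{-d/2}\ip{g_{x}}{\Op(f)g_{y}}$ for $x, y \in \R^{2d}$.
  Then $\cT$ is an isometry into $L^{2}(\R^{4d})$, and
  \begin{equation}
    \label{eq:marginals}
    \int |\cT f|^{2}\dd y = \norm{\Op(f)^{*}g_{x}}^{2},
    \qquad
    \int |\cT f|^{2}\dd x = \norm{\Op(f)g_{y}}^{2}.
  \end{equation}
  The cross-Wigner function of $g_{x}$ and $g_{y}$ is a Gaussian of width $\sqrt{\hbar}$ centered at $z = (x+y)/2$ and modulated at the frequency $k = \pm\J(x-y)/\hbar$.
  Thus $\cT f$ is, up to a phase, a windowed Fourier transform of $f$.
  By Plancherel's theorem, the $z$-marginal of $|\cT f|^{2}$ is $|f|^{2}$ smoothed at the scale $\hbar^{1/2}$, and its $k$-marginal is $|\hat{f}|^{2}$ smoothed at the scale $\hbar^{-1/2}$.
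  So if $f$ is supported in $Y$ and $\norm{f} = 1$, then
  \begin{equation*}
    \iint \bigl(\dist(z,Y)^{2} + |x-y|^{2}\bigr)\,|\cT G_{\ell}f|^{2}\dd x\dd y \le C(\hbar + \hbar^{2}\ell^{-2}) \le C\hbar^{4/5}.
  \end{equation*}
  By Chebyshev's inequality, $\cT G_{\ell}f$ has norm at most $C\hbar^{3/20}$ outside $Y^{+} \times Y^{+}$.
  By duality,
  \begin{equation*}
    \norm{G_{\ell}v}_{L^{2}(Y)} \le \norm{\cT v}_{L^{2}(Y^{+}\times Y^{+})} + C\hbar^{3/20}\norm{v}
    \qquad\text{for all } v \in L^{2}.
  \end{equation*}
  The first claim now follows from \eqref{eq:marginals}.
  For the second, write $\Op(u-u') = (U-U')^{*}AU + U'^{*}A(U-U')$ and apply one identity of \eqref{eq:marginals} to each term.
\end{proof}

\section{Recurrence in the Chaotic Set}
\label{sec:recurrence}
This section is classical, and its results hold for every $\omega$.
Define the \emph{chaotic set}
\begin{equation*}
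  P = \Bigl\{ z \in \R^{2d} \Bigm| \limsup_{s\to\infty} s^{-1}\log\norm{D\varphi_{s}(z)} > 0 \Bigr\}.
\end{equation*}
It is invariant under the flow and, up to a null set, under $\iota$.
By Sard's theorem, and since $X \ne 0$ almost everywhere, almost every point lies on a regular energy surface.
Such a surface is compact, and $|X|$ is bounded from below on it.

\subsection{Contracting Directions}
\begin{lemma}
  \label{lem:Oseledets}
  Let $\delta > 0$.
  For almost every $z$ there is $c(z) > 0$ such that the following holds for all large $N$:
  If a unit vector $\xi$ satisfies $|D\varphi_{-N}(z)\xi| \le e^{-\delta N}$, then $z \in P$ and $\dist(\xi,\R X(z)) \ge c(z)$.
\end{lemma}

\begin{proof}
  By the Oseledets theorem~\cite{BaPe}, $\R^{2d} = E^{u} \oplus E^{cs}$ at almost every point, where $E^{u}$ corresponds to the positive exponents, and $|D\varphi_{-N}(z)\xi| \ge e^{-o(N)}|\xi^{cs}|$ uniformly in $\xi$.
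  So the vectors in question approach $E^{u}$ as $N \to \infty$, and in particular $E^{u} \ne 0$.
  On the other hand, $X(z)$ has exponent zero and is a nonzero element of $E^{cs}$.
\end{proof}

\subsection{Returns in Phase Space}
Let $\Sigma$ be a regular energy surface with Liouville measure $\mathfrak{m}$.
By Pesin theory, almost every point of $P \cap \Sigma$ has a local unstable manifold of positive dimension, and $\mathfrak{m}$ has absolutely continuous conditional measures on these manifolds.
This requires neither ergodicity nor any assumption on the other exponents; see \cite{Pe,LeSt,PuSh,BaPe}.
Restricting to finitely many Pesin boxes, and to where the conditional densities are bounded, gives the form that we use.
For each $\eta > 0$ there are a set $Y \subset P \cap \Sigma$ with $\mathfrak{m}(P \cap \Sigma \setminus Y) < \eta$, constants $C, \lambda > 0$, and a disintegration $\mathfrak{m}|_{Y} = \int \mathfrak{m}_{\gamma}\dd\pi(\gamma)$, with $\pi$ finite and $\mathfrak{m}_{\gamma}$ carried by a set $\gamma$, such that
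\begin{equation}
  \label{eq:Pesin}
  \mathfrak{m}_{\gamma}(\text{any ball of radius } \varepsilon) \le C\varepsilon,
  \qquad
  |\varphi_{-s}y - \varphi_{-s}y'| \le Ce^{-\lambda s}|y-y'|
  \quad (y, y' \in \gamma,\ s \ge 0).
\end{equation}

\begin{lemma}
  \label{lem:return}
  Let $s_{*} > 0$ and $t \ge 1$.
  The measure of the set of $y \in P \cap \Sigma$ such that $\varphi_{-s}y$ is within $\varepsilon$ of $y$ or of $\iota y$ for some $s \in [s_{*},t]$ tends to zero as $t\varepsilon \to 0$.
\end{lemma}

\begin{proof}
  It suffices to work in a set $Y$ as above.
  Choose $\tau_{0} \in (0,1]$ such that $|\varphi_{\tau}\zeta - \zeta| \ge c|\tau|$ for $\zeta \in \Sigma$ and $|\tau| \le \tau_{0}$.
  Let $I \subset [s_{0},\infty)$ be an interval of length $\tau_{0}$, with $s_{0}$ to be chosen.
  Suppose that $y, y' \in \gamma$ both return in the same one of the two senses, at times $s, s' \in I$, and set $\delta = |y - y'|$.
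  By \eqref{eq:Pesin}, $\varphi_{-s'}y'$ is within $Ce^{-\lambda s_{0}}\delta$ of $\varphi_{s-s'}\varphi_{-s}y$.
  Hence, for $\tau = \pm(s-s')$,
  \begin{equation*}
    |y' - \varphi_{\tau}y| \le C(e^{-\lambda s_{0}}\delta + \varepsilon),
    \qquad\text{and so}\qquad
    \delta \le C|\tau| + C(e^{-\lambda s_{0}}\delta + \varepsilon).
  \end{equation*}
  Applying $\varphi_{-s_{1}}$ to the first inequality and using \eqref{eq:Pesin} again gives
  \begin{equation*}
    c|\tau| \le |\varphi_{\tau}\varphi_{-s_{1}}y - \varphi_{-s_{1}}y| \le Ce^{-\lambda s_{1}}\delta + Ce^{Cs_{1}}(e^{-\lambda s_{0}}\delta + \varepsilon).
  \end{equation*}
  Taking first $s_{1}$ and then $s_{0}$ large, we obtain $\delta \le C\varepsilon$.
  So the points of $Y$ that return at a time in $I$ have measure $O(\varepsilon)$, and those that return at a time in $[s_{0},t]$ have measure $O(t\varepsilon)$.

  The set of points that return at a time in $[s_{*},s_{0}]$ decreases, as $\varepsilon \to 0$, to the set of exact returns.
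  If $\varphi_{-s}y = y$, then the same holds with a multiple of $s$ in $[s_{0},2s_{0}]$, and such points are null in $Y$ by the above.
  If $\varphi_{-s}y = \iota y$, then $\varphi_{-s/2}y$ has zero momentum.
  Such points lie in the flow-out of $\Sigma \cap \{p = 0\}$, whose dimension is at most $d < 2d-1$.
\end{proof}

\subsection{Returns in Configuration Space}
\begin{proposition}
  \label{prop:return}
  Fix $E$ and $R$, and let $r \to 0$ with $1 \le t \le r^{-1/10}$.
  Then the set of $z \in P \cap K_{E}$ such that
  \begin{equation*}
    |q(s) - q| \le Rr
    \quad\text{for some $s$ with}\quad
    2Rr/|p| \le |s| \le t
  \end{equation*}
  has measure tending to zero.
\end{proposition}

\begin{proof}
  By time reversal we may assume that $s < 0$, and we may restrict to $|p| \ge v$ for a fixed $v > 0$.
  Since the force is bounded on $K_{E}$, no such return occurs for $|s| \le s_{*} = cv$.
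  At a return, conservation of energy gives $|p(s)| = |p| + O(r)$.

  Set $\varepsilon = r^{1/5}$.
  If the lines $\R p(s)$ and $\R p$ make an angle of at most $\varepsilon$, then $\varphi_{s}z$ is within $C\varepsilon$ of $z$ or of $\iota z$.
  These points have measure $o(1)$, by Lemma~\ref{lem:return} and dominated convergence in the energy.

  Let $A$ be the set of points with a return at a larger angle, and let $\varepsilon' = c_{1}\varepsilon$ with $c_{1}$ small.
  Fix an orbit in $K_{E}$ and cover $[-t,1]$ by $O(t/\varepsilon)$ intervals $I$ of length $\varepsilon'$.
  Suppose that the orbit is in $A$ at a time $s' \in [0,\varepsilon']$, with the return taking place at the time $s'' \in I$.
  The derivative of $(s',s'') \mapsto q(s') - q(s'')$ has least singular value at least $c\varepsilon$ at this pair, and varies by $O(\varepsilon')$ on $[0,\varepsilon'] \times I$.
  So all such pairs in this square lie in a set of diameter $O(r/\varepsilon)$.
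  The orbit therefore spends a time $O(tr/\varepsilon^{2})$ in $A$ during $[0,\varepsilon']$.
  Invariance of the measure gives $|A| = O(tr/\varepsilon^{3}) = o(1)$.
\end{proof}

\section{Refocusing of High Frequencies}
\label{sec:refocusing}
We now identify the part of a symbol that refocuses in a short logarithmic time, and show that a single term of \eqref{eq:W} is enough to displace the refocusing directions.

\subsection{Scales}
Let $L = \log(1/\hbar)$.
Finitely many factors $e^{CN}$ appear below; choose $c_{0} > 0$ so small that each is at most $\hbar^{-1/100}$ when $N \le c_{0}L$.
Given $T \ge c_{0}$ and $t \in [c_{0}L, TL]$, set
\begin{equation*}
  m = \lceil T/c_{0}\rceil,
  \qquad
  N = t/m,
  \qquad
  \theta = \hbar^{1/(100m)}.
\end{equation*}
Thus $[0,t]$ consists of a \emph{bounded} number $m$ of intervals of length $N \in [c_{0}L/m, c_{0}L]$.
Let $r = 2^{-n}$ and $w$ be the largest powers of two below $L^{-20}$ and $\hbar^{1/10}$, respectively.
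Then $2^{-n^{2}} = \hbar^{o(1)}$ and $we^{CN} \ll \theta \ll r^{2}$.

We partition $\R^{2d}$ into dyadic \emph{boxes} $\bx$ of side $r$, and these into dyadic \emph{cubes} $Q$ of side $w$ with centers $z_{Q}$.
A quantity is \emph{negligible} if it is $O(\hbar^{c})$ for some $c > 0$; it remains so when multiplied by a power of $L$.
All estimates are for small $\hbar$ and are uniform in $t$.

\subsection{The Refocusing Operator}
For each cube, define the cone of frequencies
\begin{equation*}
  \Gamma_{Q} = \bigl\{ k \in \R^{2d} \bigm| |D\varphi_{-N}(z_{Q})\J k| \le \theta|k| \bigr\}.
\end{equation*}
We normalize the Fourier transform to be unitary.

\begin{proposition}
  \label{prop:refocusing}
  Let $\ell \ge \hbar^{3/5}$, $\ell' = \theta^{-3}\ell \le \hbar^{2/5}$, and $\cD = G_{\ell'}\cL_{N}(1 - G_{\ell})$.
  Then, for all $f \in L^{2}$,
  \begin{equation*}
    \norm{\cD f}^{2} \le C\sum_{Q}\int_{\Gamma_{Q}} \bigl|\widehat{\one_{Q}f}\bigr|^{2}\dd k + C\theta^{2}\norm{f}^{2}.
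  \end{equation*}
\end{proposition}

\begin{proof}
  Let $\norm{b} = 1$, $F_{0} = (G_{\ell'}b) \circ \varphi_{-N}$, and $F = \cD^{*}b = (1 - G_{\ell})F_{0}$.
  Take cutoffs $\chi_{Q}$ equal to one on $Q$, supported in $2Q$, and with gradients $O(1/w)$.
  Then $\ip{\cD f}{b} = \sum_{Q}\ip{\one_{Q}f}{\chi_{Q}F}$, and so it suffices to show that
  \begin{equation}
    \label{eq:outside}
    \sum_{Q}\int_{\R^{2d}\setminus\Gamma_{Q}} \bigl|\widehat{\chi_{Q}F}\bigr|^{2}\dd k \le C\theta^{2}.
  \end{equation}

  The multiplier of $1 - G_{\ell}$ is $O(\ell|k|)$, and thus $F = \ell\dv F_{1}$ with $\norm{F_{1}} \le C$.
  Hence $\chi_{Q}F = \ell\dv(\chi_{Q}F_{1}) - \ell\,\nabla\chi_{Q}\cdot F_{1}$, and the frequencies $|k| \le \theta/\ell$ contribute at most $C(\theta + \ell/w)^{2} \le C\theta^{2}$.

  For the other frequencies, let $M(z) = D\varphi_{-N}(z)^{-T} = \J D\varphi_{-N}(z)\J^{-1}$.
  The chain rule gives
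  \begin{equation*}
    \norm{M\nabla F_{0}} = \norm{\nabla G_{\ell'}b} \le C/\ell',
    \qquad
    \norm{\nabla F_{0}} \le Ce^{CN}/\ell'.
  \end{equation*}
  Since $M$ is Lipschitz with constant $Ce^{CN}$, we have on $2Q$
  \begin{equation*}
    |M(z_{Q})\nabla F| \le (1 + G_{\ell})|M\nabla F_{0}| + Cwe^{CN}(1 + G_{2\ell})|\nabla F_{0}|.
  \end{equation*}
  Therefore $\sum_{Q}\norm{M(z_{Q})\nabla(\chi_{Q}F)}^{2} \le C(1/\ell' + e^{CN}/w)^{2} \le C/\ell'^{2}$.
  If $k \notin \Gamma_{Q}$ and $|k| > \theta/\ell$, then $|M(z_{Q})k| > \theta^{2}/\ell = 1/(\theta\ell')$.
  Chebyshev's inequality completes the proof of \eqref{eq:outside}.
\end{proof}

\subsection{Passage through a Random Bump}
\label{ssec:passage}
For $\alpha \in \Z^{d}$, let $B_{\alpha}(R) \subset \R^{d}$ be the closed ball of radius $Rr$ about $r\alpha$.
The term $(n,\alpha)$ of \eqref{eq:W} is supported in $B_{\alpha}(2d)$.
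We say that an orbit \emph{visits} such a ball when its position does.

Call a box with center $(q_{0},p_{0})$ \emph{moving} if $|p_{0}| \ge r^{1/4}$.
For all $z$ in such a box, let $\alpha(z)$ be one fixed lattice point nearest to $q_{0}/r - 10d\,p_{0}/|p_{0}|$.
This does not depend on $\omega$, and
\begin{equation}
  \label{eq:position}
  \bigl| q/r - \alpha(z) - 10d\,p/|p| \bigr| \le d.
\end{equation}
For $z$ in a bounded set, the velocity changes by $o(|p|)$ during $|s| \le 40dr/|p|$.
So the orbit of $z$ has just crossed the balls $B_{\alpha(z)}(R)$, $2d \le R \le 6d$, along an almost straight line, and has no other visit to them in this time range.
We call this crossing the \emph{last passage}.
The point $z$ is \emph{recurrent} if its orbit has any other visit to $B_{\alpha(z)}(6d)$ during $[-t,t]$.
Proposition~\ref{prop:return} with $R = 20d$ gives
\begin{equation}
  \label{eq:nonrecurrent}
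  |\{ z \in P \cap K_{E} \mid z \text{ is recurrent, or its box is not moving} \}| = o(1).
\end{equation}

Let $Q$ lie in a moving box.
If the last passage is the only visit of the orbit of $z_{Q}$ to $B_{\alpha(z_{Q})}(3d)$ during $[-N,0]$, set
\begin{equation*}
  \Gamma'_{Q}(V) = \{ k \in \Gamma_{Q} \mid \dist(\J k, \R X(z_{Q})) \ge r|k| \},
\end{equation*}
and otherwise let $\Gamma'_{Q}(V)$ be empty.

\begin{proposition}
  \label{prop:passage}
  Let $Q$ lie in a moving box within a fixed bounded set, let $\alpha = \alpha(z_{Q})$, and let $k \ne 0$.
  For any values of the variables other than $\omega_{n,\alpha}$, the probability with respect to $\omega_{n,\alpha}$ that $k \in \Gamma'_{Q}(V)$ is at most $\theta^{1/2}$.
\end{proposition}

The proof is a calculation with Jacobi fields, and is given in Appendix~\ref{app:passage}.
It shows that the bump spreads the direction of a tangent vector even when the point at which the orbit leaves the bump is held fixed.

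\section{Dynamics of Expectation Values beyond the Ehrenfest Time}
\label{sec:main}
\subsection{Two Families of Observables}
We prove the correspondence in two cases at once.
The first gives the theorem, and the second gives the quantum non-return estimate needed in both.
\begin{itemize}
\item \emph{Case I.}
  Here $a \in C_{c}^{\infty}(\R^{2d})$ is a fixed observable, $\mathsf{p} = 2$, $\ell_{*} = \hbar^{3/5}$, and $\norm{u}_{Y} = \norm{u}_{L^{2}(Y)}$.
\item \emph{Case II.}
  Here $a$ is the family of symbols $a_{\bx} = G_{\sqrt{\hbar}}\one_{\bx}$ of the operators $\Pi_{\bx}$, indexed by the boxes in $[-\lfloor L\rfloor,\lfloor L\rfloor]^{2d}$.
  We set $\mathsf{p} = 1$, $\ell_{*} = \hbar^{1/2}$, and $\norm{u}_{Y} = \sum_{\bx}\norm{u_{\bx}}_{L^{1}(Y)}$.
\end{itemize}
In neither case does $a$ depend on $\omega$.
The family in Case~II has at most $L^{C}$ members, so an error that is negligible in $L^{2}$ for each member is negligible in $\norm{\,\cdot\,}_{K_{E}}$.
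For $0 \le j \le m$, put
\begin{equation*}
  \ell_{j} = \hbar^{-1/20}\theta^{-3j}\ell_{*},
  \qquad
  e_{j}(E) = \bigl\| G_{\ell_{j}}(\cE_{jN} - \cL_{jN})a \bigr\|_{K_{E}}.
\end{equation*}
Note that $\ell_{m} = \hbar^{0.52}$ in Case~I and $\ell_{m} = \hbar^{0.42}$ in Case~II.
We abbreviate $G_{*} = G_{\ell_{*}}$.

For $S \subset \Z^{d}$, let $V^{S}$ be the potential obtained by setting $\omega_{n,\beta} = 0$ for $\beta \in S$.
A superscript $S$ on any evolution refers to this potential.
Define
\begin{equation*}
  \rho^{S}_{j}(z) = \bigl\| (U(jN) - U^{S}(jN))g_{z} \bigr\| + \one\bigl\{\text{the orbit of $z$ visits } \textstyle\bigcup_{\beta\in S}B_{\beta}(2d) \text{ during } [0,jN]\bigr\}.
\end{equation*}
If $u$ is either $\cE_{jN}a$ or $\cL_{jN}a$, then for every bounded measurable set $Y$, up to negligible errors,
\begin{equation}
  \label{eq:local}
  \norm{G_{*}u}_{Y}^{\mathsf{p}} \le C|Y^{+}|,
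  \qquad
  \bigl\| G_{*}(u - u^{S}) \bigr\|_{Y}^{\mathsf{p}} \le C\int_{Y^{+}}\rho^{S}_{j}\dd z.
\end{equation}
For $\cL$ this holds because $u$ is bounded (in $\ell^{1}$ in Case~II) and equals $u^{S}$ where the indicator vanishes.
For $\cE$ in Case~I it is Lemma~\ref{lem:local}, together with the Calder\'on--Vaillancourt theorem.
For $\cE$ in Case~II we have $G_{*}u_{\bx}(z) = \ip{U(jN)g_{z}}{\Pi_{\bx}U(jN)g_{z}}$, and any sum $\sum_{\bx}\pm\Pi_{\bx}$ has norm at most one.

\subsection{Resampling the Potential}
This subsection contains all the probability in the proof.
Let $\kappa = \lfloor\log L\rfloor$.
For a given $E$, choose a set $\mathbb{A}_{E} \subset \Z^{d}$, independent of $\omega$, that contains $\alpha(z)$ for all $z$ in moving boxes with $|z| \le R_{E} + 1$.
We take its cardinality to be comparable to $r^{-d}$ and divisible by $\kappa$.
For $S \subset \mathbb{A}_{E}$ with $\kappa$ elements and $\alpha \in S$, define
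\begin{equation*}
  \Xi(S,\alpha) = \sum_{f}\sum_{Q}\int_{\Gamma'_{Q}(V^{S\setminus\{\alpha\}})} \bigl|\widehat{\one_{Q}f}\bigr|^{2}\dd k.
\end{equation*}
Here $Q$ runs over the cubes in moving boxes with $\alpha(z_{Q}) = \alpha$ and $|z_{Q}| \le R_{E}$.
The function $f$ runs over $G_{*}\cE^{S}_{jN}a$ and $G_{*}\cL^{S}_{jN}a$ for $j < m$, in both cases and for all members of the family.
We say that $\alpha$ is \emph{exceptional} in $S$ if $\Xi(S,\alpha) > \theta^{1/4}$.

\begin{lemma}
  \label{lem:exceptional}
  With probability $1 - O(\hbar^{\infty})$, every set $S \subset \mathbb{A}_{E}$ with $\kappa$ elements has fewer than $\sqrt{\kappa}$ exceptional elements.
\end{lemma}

\begin{proof}
  Fix $S$ and condition on all variables other than $\omega_{n,\beta}$, $\beta \in S$.
  This fixes the functions $f$, and $\Xi(S,\alpha)$ then depends only on $\omega_{n,\alpha}$.
  By Proposition~\ref{prop:passage} and Fubini's theorem, its mean is at most $\theta^{1/2}\sum_{f}\norm{f}^{2} \le L^{C}\theta^{1/2}$.
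  So the elements of $S$ are exceptional independently, each with probability at most $\theta^{1/5}$.
  A union bound shows that the claim fails with probability at most $(Cr^{-d})^{\kappa}\,2^{\kappa}\,\theta^{\sqrt{\kappa}/5}$.
  The first two factors are $\hbar^{-o(1)}$, and the last is $O(\hbar^{\infty})$ because $\kappa \to \infty$.
\end{proof}

Let $M$ be a large integer, to be chosen in terms of $T$, and consider the net
\begin{equation}
  \label{eq:net}
  \hbar \in \{ i^{-1/M} \mid i = 2, 3, \dots \},
  \qquad
  t \in L^{-1}\Z \cap [c_{0}L,TL].
\end{equation}
By the Borel--Cantelli lemma, for almost every $\omega$ and every integer $E$, the conclusion of Lemma~\ref{lem:exceptional} holds at all but finitely many points of this net.
In the next two subsections we fix such an $\omega$, and all limits are taken along the net.

\subsection{Quantum Non-return}
Given a partition of $\mathbb{A}_{E}$ into sets of $\kappa$ elements, we write $S(\alpha)$ for the set containing $\alpha$, and $S(z) = S(\alpha(z))$.
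Integrals and sets involving $\alpha(z)$ are restricted to moving boxes.

\begin{lemma}
  \label{lem:nonreturn}
  Let $j < m$, and suppose that in Case~II we have $e_{i}(E') \to 0$ for all $i < j$ and all $E'$.
  Then, for each $E$, the partition of $\mathbb{A}_{E}$ can be chosen so that:
  \begin{enumerate}
  \item[(i)] The set of $z \in K_{E}$ whose orbit visits $B_{\beta}(4d)$ during $[-t,t]$, for some $\beta \in S(z)$ other than $\alpha(z)$, has measure $o(1)$.
  \item[(ii)] $\displaystyle\int_{P\cap K_{E}}\rho^{S(z)}_{j}(z)\dd z = o(1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\mu_{i,z}$ be the Husimi measure of $U(iN)g_{z}$, and let $\mathsf{T}_{\beta}(R)$ be the set of points whose orbit visits $B_{\beta}(R)$ during $[0,N]$.

  Let us first choose the partition.
  For $z \in K_{E}$, set
  \begin{equation*}
    \nu_{\beta}(z) = \one\{\text{the orbit of $z$ visits $B_{\beta}(4d)$ during } [-t,t]\} + \sum_{i<m}\mu_{i,z}\bigl(K_{E+4} \cap \mathsf{T}_{\beta}(3d)\bigr).
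  \end{equation*}
  An orbit of bounded speed visits $O(t/r)$ of these balls during $[-t,t]$, and hence $\sum_{\beta}\nu_{\beta}(z) \le Ct/r$.
  In a uniformly random partition, a given $\beta \ne \alpha(z)$ belongs to $S(z)$ with probability at most $C\kappa r^{d}$.
  So some partition satisfies
  \begin{equation}
    \label{eq:cross}
    \int_{K_{E}}\ \sum_{\beta\in S(z)\setminus\{\alpha(z)\}}\nu_{\beta}(z)\dd z \le C\kappa t r^{d-1} = o(1).
  \end{equation}
  This proves (i).
  Together with \eqref{eq:nonrecurrent}, it also takes care of the indicator in $\rho^{S(z)}_{j}$.

  Next we bound the quantum term by Husimi measures.
  Let $Z = K_{E+4} \setminus \bigcup_{\beta\in S}\mathsf{T}_{\beta}(3d)$.
  For $y \in Z$, the orbit stays at a distance of at least $r$ from the support of $V - V^{S}$ during $[0,N]$.
  Duhamel's formula and \eqref{eq:moment} then give $\norm{(U(N) - U^{S}(N))g_{y}} \le \hbar^{d+1}$.
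  Writing a unit vector as $\psi = \Pi_{Z}\psi + \Pi_{Z^{c}}\psi$, we obtain
  \begin{equation*}
    \bigl\| (U(N) - U^{S}(N))\psi \bigr\| \le C\hbar + 2\ip{\psi}{\Pi_{Z^{c}}\psi}^{1/2}.
  \end{equation*}
  Since $U(jN) - U^{S}(jN) = \sum_{i<j}U^{S}((j-1-i)N)\,(U(N) - U^{S}(N))\,U(iN)$, it follows that
  \begin{equation}
    \label{eq:telescope}
    \bigl\| (U(jN) - U^{S}(jN))g_{z} \bigr\| \le C\hbar + 2\sum_{i<j}\mu_{i,z}(Z^{c})^{1/2}.
  \end{equation}

  By Lebesgue's differentiation theorem, there is a family $\mathcal{F}$ of moving boxes that meet $K_{E}$ and whose union differs from $P \cap K_{E}$ by a set of measure $o(1)$.
  For $\bx \in \mathcal{F}$, with lattice point $\alpha$, define
  \begin{equation*}
    Y_{\bx} = K_{E+4} \setminus \mathsf{T}_{\alpha}(3d),
    \qquad
    Y'_{\bx} = K_{E+3} \setminus \mathsf{T}_{\alpha}(4d),
    \qquad
    Y''_{\bx} = K_{E+2} \setminus \mathsf{T}_{\alpha}(5d).
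  \end{equation*}
  As $re^{-CN} \gg \hbar^{1/4}$, we have $(Y''_{\bx})^{+} \subset Y'_{\bx}$ and $(Y'_{\bx})^{+} \subset Y_{\bx}$.
  In view of \eqref{eq:cross}, \eqref{eq:telescope}, and the Cauchy--Schwarz inequality, it remains to show that
  \begin{equation}
    \label{eq:remains}
    \sum_{\bx\in\mathcal{F}}\int_{\bx}\mu_{i,z}(Y_{\bx})\dd z \ge \sum_{\bx\in\mathcal{F}}|\bx| - o(1)
    \qquad (i < j).
  \end{equation}
  By Fubini's theorem, the integral over $\bx$ equals $\int_{Y_{\bx}}G_{\sqrt{\hbar}}\cE_{-iN}a_{\bx}$, whose integrand is nonnegative.
  The family of Case~II is invariant under $\iota$, so the hypothesis also holds at negative times.
  Therefore, up to errors $o(1)$,
  \begin{equation*}
    \sum_{\bx}\int_{Y_{\bx}}G_{\sqrt{\hbar}}\cE_{-iN}a_{\bx}
    \ge \sum_{\bx}\int_{Y'_{\bx}}G_{\ell_{i}}\cE_{-iN}a_{\bx}
    \ge \sum_{\bx}\int_{Y'_{\bx}}G_{\ell_{i}}\cL_{-iN}a_{\bx}
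    \ge \sum_{\bx}|\bx \cap \varphi_{-iN}Y''_{\bx}|.
  \end{equation*}
  The middle step uses $e_{i}(E+3) \to 0$, and the last uses that $\norm{a_{\bx} - \one_{\bx}}_{L^{1}}$ is negligible.
  Every non-recurrent $z \in \bx$ has $\varphi_{iN}z \in Y''_{\bx}$.
  So \eqref{eq:remains} follows from \eqref{eq:nonrecurrent}.
\end{proof}

\subsection{The Induction}
\begin{proposition}
  \label{prop:induction}
  In both cases, $e_{j}(E) \to 0$ for all $j \le m$ and all $E$.
\end{proposition}

\begin{proof}
  Clearly $e_{0} = 0$.
  Suppose that the claim holds up to some $j < m$, and let $E$ be an integer.
  Set $\cD = G_{\ell_{j+1}}\cL_{N}(1 - G_{\ell_{j}})$ and $f_{j} = (\cE_{jN} - \cL_{jN})a$.
  Lemma~\ref{lem:standard}, applied to the adjoints, gives the operator bounds
  \begin{equation*}
    \bigl\| G_{\ell_{j+1}}(\cE_{N} - \cL_{N}) \bigr\| \le C\hbar^{2}e^{CN}\ell_{0}^{-3},
    \qquad
    \norm{\cD(1 - G_{*})} \le Ce^{CN}\ell_{*}/\ell_{0},
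  \end{equation*}
  and both are negligible.
  Hence, up to a negligible error,
  \begin{equation*}
    G_{\ell_{j+1}}f_{j+1} = G_{\ell_{j+1}}\cL_{N}G_{\ell_{j}}f_{j} + \cD G_{*}f_{j}.
  \end{equation*}
  The operators $G_{\ell}$ and $\cL_{N}$ are contractions on $L^{1}$ and $L^{2}$, and $\cL_{N}$ preserves the energy.
  So the first term has norm at most $e_{j}(E+1) + o(1)$ on $K_{E}$.
  Let $O \subset K_{E+3}$ be the union of the cubes that meet $K_{E+2}$.
  It remains to prove that
  \begin{equation}
    \label{eq:goal}
    \norm{\cD\one_{O}G_{*}u}_{K_{E}} = o(1)
    \qquad\text{for } u = \cE_{jN}a \text{ and for } u = \cL_{jN}a.
  \end{equation}

  Take the partition of $\mathbb{A}_{E+3}$ given by Lemma~\ref{lem:nonreturn}, and sort the cubes in $O$ into three classes.
  A cube is \emph{inactive} if $\Gamma_{Q} = \{0\}$, and \emph{active} otherwise.
  An active cube is \emph{good} if it lies in a moving box, $\alpha = \alpha(z_{Q})$ is not exceptional in $S = S(\alpha)$, and $\Gamma_{Q} = \Gamma'_{Q}(V^{S\setminus\{\alpha\}})$.
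  The other active cubes are \emph{bad}.

  We claim that the bad cubes have total measure $o(1)$, and that the good cubes lie in $P$ up to a set of measure $o(1)$.
  If $z$ lies in an active cube $Q$, then every unit vector $\xi \in \J\Gamma_{Q}$ satisfies $|D\varphi_{-N}(z)\xi| \le 2\theta$.
  By Lemma~\ref{lem:Oseledets}, after discarding a set of points $z$ of measure $o(1)$, we have $z \in P$ and $\dist(\xi,\R X(z)) \ge 2r$ for all these $\xi$.
  We discard also the points in \eqref{eq:nonrecurrent} and those in Lemma~\ref{lem:nonreturn}~(i).
  Finally we discard those for which $\alpha(z)$ is exceptional in $S(z)$.
  Each lattice point accounts for a measure $O(r^{d})$, and at most a fraction $\kappa^{-1/2}$ of them are exceptional, so these too have measure $o(1)$.
  Suppose now that some $z \in Q$ remains.
  The orbits of $z$ and $z_{Q}$ stay within $Cwe^{CN} \ll r$ of each other during $[-N,0]$.
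  So in this time the orbit of $z_{Q}$ visits $B_{\alpha}(3d)$ only in its last passage, and does not visit $B_{\beta}(3d)$ for any other $\beta \in S$.
  This orbit and its linearization are thus the same for $V$ and $V^{S\setminus\{\alpha\}}$, and $Q$ is good.
  The claim follows.

  Let $Y_{\rm in}$ and $Y_{\rm bad}$ be the unions of the inactive and of the bad cubes, and let $Y_{\alpha}$ be the union of the good cubes with lattice point $\alpha$.
  We split $\one_{O}G_{*}u = F' + F''$ with
  \begin{equation*}
    F' = \one_{Y_{\rm in}}G_{*}u + \sum_{\alpha}\one_{Y_{\alpha}}G_{*}u^{S(\alpha)},
    \qquad
    F'' = \one_{Y_{\rm bad}}G_{*}u + \sum_{\alpha}\one_{Y_{\alpha}}G_{*}\bigl(u - u^{S(\alpha)}\bigr).
  \end{equation*}
  Only lattice points that are not exceptional occur here.
  So Proposition~\ref{prop:refocusing} gives, for each member of the family,
  \begin{equation*}
    \norm{\cD F'}^{2} \le C\sum_{\alpha}\Xi(S(\alpha),\alpha) + L^{C}\theta^{2} \le L^{C}\theta^{1/4},
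  \end{equation*}
  which is negligible.
  For any union $Y \subset O$ of cubes, $|Y^{+}\setminus Y| \le C\hbar^{1/4}/w$ is negligible as well.
  Hence \eqref{eq:local}, the above claim, and Lemma~\ref{lem:nonreturn}~(ii) yield
  \begin{equation*}
    \norm{F''}_{O}^{\mathsf{p}} \le C|Y_{\rm bad}| + C\int_{P\cap K_{E+3}}\rho^{S(z)}_{j}(z)\dd z + o(1) = o(1).
  \end{equation*}
  Since $\cD$ has norm at most two on $L^{1}$ and on $L^{2}$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The Correspondence Theorem}
We can now state and prove the main result.

\begin{theorem}
  \label{thm:main}
  Let $d \ge 2$, and let $V_{0} \in C^{\infty}(\R^{d};\R)$ tend to $+\infty$ at infinity and have bounded derivatives of every order $\ge 2$.
  Then, for almost every $\omega$, the potential $V = V_{0} + W_{\omega}$ defined by \eqref{eq:W} has the following property:
  For every $T > 0$, $a \in L^{2}(\R^{2d})$, $\mathcal{C} \in \mathbb{H}_{d}$, and compact $K \subset \R^{2d}$,
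  \begin{equation*}
    \lim_{\hbar\to0}\ \sup_{|t| \le T\log(1/\hbar)} \int_{K} \left| \ip{U(t)\psi_{z}}{\Op(a)U(t)\psi_{z}} - \int_{\R^{2d}} a(\varphi_{t}\zeta)\,\cW_{z}(\zeta)\dd\zeta \right|^{2}\dd z = 0.
  \end{equation*}
\end{theorem}

\begin{proof}
  By \eqref{eq:difference}, we need to estimate $F(\hbar,t) = \norm{\cW_{0} * (\cE_{t} - \cL_{t})a}_{L^{2}(K)}$.
  Since $F \le 2\norm{a}$, it suffices to treat a countable $L^{2}$-dense set of $a \in C_{c}^{\infty}$ and integer values of $T$.
  The null set of $\omega$ is then the union of countably many, and it will not depend on $\mathcal{C}$ or $K$.
  Time reversal reduces the claim to $t \ge 0$, and for $t \le c_{0}L$ it follows from \eqref{eq:Egorov}.

  At a point of the net~\eqref{eq:net}, use Case~I.
  Since $\ell_{m} = \hbar^{0.52} \ll \sqrt{\hbar}$, convolution with $\cW_{0}$ is the composition of $G_{\ell_{m}}$ and convolution with a Gaussian probability density of width $O(\sqrt{\hbar})$.
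  Hence $F(\hbar,t) \le e_{m}(E) + O(\hbar^{\infty})$ for large $E$, and this tends to zero by Proposition~\ref{prop:induction}.

  It remains to leave the net.
  The function $F$ is Lipschitz in $t$, uniformly in $\hbar$, because the generators of $\cE_{t}$ and $\cL_{t}$ applied to $a$ are bounded in $L^{2}$.
  By \eqref{eq:Egorov} and the explicit form of $\cW_{0}$, its local Lipschitz constant in $\hbar$ is $O(\hbar^{-CT-1})$.
  The spacings of the net are $1/L$ in $t$ and $O(\hbar^{M+1})$ in $\hbar$, so any $M > CT$ will do.
\end{proof}

\begin{remark}
  The law of $W_{\omega}$ is a compactly supported measure on the Schwartz space, and $V_{0}$ is arbitrary.
  So the Schwartz functions $W$ for which $V_{0} + W$ satisfies \eqref{eq:main} form a prevalent set in the sense of \cite{HSY}; in particular they are dense.
\end{remark}

\begin{remark}
  The theorem gives no rate of convergence, since Lemma~\ref{lem:Oseledets} and \eqref{eq:Pesin} come with none.
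  For the same reason the number $m$ of steps must stay bounded, and we do not reach times polynomial in $1/\hbar$.
  Nothing is claimed for an individual center $z$ or for a prescribed potential.
\end{remark}

\section{Regular and Chaotic Wave Packets}
\label{sec:consequences}
Theorem~\ref{thm:main} turns questions about expectation values into classical ones.
Let us use it to see when a single trajectory describes the wave packet.
We say that a bounded invariant set $P_{0} \subset P$ has the \emph{Kolmogorov property} if every bounded measurable function on $P_{0}$ that is constant along unstable manifolds, off a null set, is invariant under the flow.
By \cite[Theorem~B]{LeYo}, this holds when almost every ergodic component in $P_{0}$ is a K-flow.

\begin{corollary}
  \label{cor:dichotomy}
  Let $V$ be as in Theorem~\ref{thm:main}, let $a \in C_{c}^{\infty}(\R^{2d})$, and let $\bar{a}$ be its Birkhoff average along the flow.
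  \begin{enumerate}
  \item[(i)] For every $T > 0$ and compact $K$,
    \begin{equation*}
      \lim_{\hbar\to0}\ \sup_{|t|\le T\log(1/\hbar)}\int_{K\setminus P}\bigl|\langle a\rangle_{z}(t) - a(\varphi_{t}z)\bigr|^{2}\dd z = 0.
    \end{equation*}
  \item[(ii)] If $P_{0} \subset P$ has the Kolmogorov property, then
    \begin{equation*}
      \lim_{T\to\infty}\ \limsup_{\hbar\to0}\int_{P_{0}}\bigl|\langle a\rangle_{z}(T\log(1/\hbar)) - \bar{a}(z)\bigr|^{2}\dd z = 0.
    \end{equation*}
  \end{enumerate}
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:main}, we may replace $\langle a\rangle_{z}(t)$ by $\cW_{0} * (a \circ \varphi_{t})(z)$.

  For (i), take $t \ge 0$, $N = c_{0}L$, and $m = \lceil T/c_{0}\rceil$.
  The exponents vanish outside $P$ and the flow preserves measure.
  So, for all $z \in K \setminus P$ outside a set of measure $o(1)$, we have $2\norm{D\varphi_{s}(\varphi_{jN}z)} \le \hbar^{-1/(20m)}$ for $0 \le s \le N$ and $j < m$.
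  By Lemma~\ref{lem:standard}, the same bound without the factor two holds within $\hbar^{1/4}$ of $\varphi_{jN}z$.
  The ball of radius $\hbar^{2/5}$ about $z$, which carries almost all of $\cW_{z}$, therefore stays within $\hbar^{7/20}$ of the orbit of $z$.

  For (ii), write $a = \bar{a}\one_{P_{0}} + a\one_{P_{0}^{c}} + b$ with $b = (a - \bar{a})\one_{P_{0}}$.
  The first term is invariant and contributes $\bar{a} + o(1)$ in $L^{2}(P_{0})$.
  The contribution of the second is bounded by $C\,\cW_{0} * \one_{P_{0}^{c}}$, which tends to zero there.
  For the third we follow an argument of Coud\`ene~\cite{Cou}.
  Along any sequence with $\hbar \to 0$ and $t/L \to \infty$, write
  \begin{equation*}
    \norm{\cW_{0} * \cL_{t}b}^{2} = \ip{b}{f},
    \qquad
    f = (\cW_{0} * \cW_{0} * \cL_{t}b) \circ \varphi_{-t}.
  \end{equation*}
  The functions $f$ are uniformly bounded, and $|f(y) - f(y')| \le C\hbar^{-1/2}|\varphi_{-t}y - \varphi_{-t}y'| \to 0$ when $y$ and $y'$ lie on the same unstable manifold.
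  By the Banach--Saks theorem, every weak limit point of $f$ in $L^{2}(P_{0})$ is an almost everywhere limit of averages of these functions, and so is constant along unstable manifolds.
  It is then invariant, and hence orthogonal to $b$.
\end{proof}

\begin{remark}
  A compactly supported weak limit of Gaussian measures is a point mass.
  So no Gaussian dynamics, with or without the correction term of \cite{OhTr}, reproduces the limit in (ii), whereas \eqref{eq:IVR} is correct in both regimes.
  Numerical evidence suggests that $|P| > 0$ for typical potentials, but to our knowledge this has not been proved.
  Theorem~\ref{thm:main} does not depend on the answer.
\end{remark}

\appendix

\section{Verification of the Semiclassical Estimates}
\label{app:standard}
Here we prove Lemma~\ref{lem:standard}.
The bounds on $\varphi_{t}$ follow from Gronwall's inequality.
The generator of $\cE_{t}$ is $p\cdot\nabla_{q} - \rmi\Theta_{\hbar}(q,-\rmi\nabla_{p})$, where
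\begin{equation*}
  \Theta_{\hbar}(q,\eta) = \frac{V(q + \hbar\eta/2) - V(q - \hbar\eta/2)}{\hbar},
\end{equation*}
and that of $\cL_{t}$ is the same with $\Theta_{0} = \eta\cdot\nabla V(q)$.
After a Fourier transform in $p$, the operator $\Theta_{\hbar}$ is a multiplication.
Taylor's formula gives
\begin{equation*}
  |\partial_{q}^{\beta}\Theta_{\hbar}| \le C_{\beta}|\eta| \quad (|\beta| \ge 1),
  \qquad
  |\Theta_{\hbar} - \Theta_{0}| + \hbar|\partial_{\hbar}\Theta_{\hbar}| \le C\hbar^{2}|\eta|^{3}.
\end{equation*}
By the first bound, the commutator of the generator with a derivative of order $j$ is bounded from $H^{j}$ to $L^{2}$, and the Sobolev estimates follow from Gronwall's inequality.
The second bound and Duhamel's formula then give \eqref{eq:Egorov}.

For \eqref{eq:moment}, translate $U(t)g_{z}$ in phase space by $-\varphi_{t}z$ and set $x = \sqrt{\hbar}\,y$.
Up to a phase, the result solves $\rmi\partial_{t}\phi = (-\Delta/2 + V_{t})\phi$ with a fixed Gaussian initial condition, where
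\begin{equation*}
  V_{t}(y) = \hbar^{-1}\bigl[V(q(t) + \sqrt{\hbar}\,y) - V(q(t)) - \sqrt{\hbar}\,\nabla V(q(t))\cdot y\bigr].
\end{equation*}
We have $|\nabla V_{t}(y)| \le C|y|$, and the higher derivatives of $V_{t}$ are uniformly bounded.
Commuting the equation with $y^{\beta}\partial^{\gamma}$ shows that $\sum_{|\beta|+|\gamma|\le2d+6}\norm{y^{\beta}\partial^{\gamma}\phi}$ grows at most exponentially, which gives \eqref{eq:moment}.

\section{Derivation of the Passage Estimate}
\label{app:passage}
Here we prove Proposition~\ref{prop:passage}.
We reverse time, so that $z = (q,p) = \iota z_{Q}$ is about to enter the bump, and put $\xi = \iota\J k/|k|$.
Write $\nu = \omega_{n,\alpha}$ and $\sigma = \sigma_{n,\alpha}$, and let $\tilde{\varphi}$ be the flow with $\nu = 0$.
We must bound the probability that $|D\varphi_{N}(z)\xi| \le \theta$ and that the orbit crosses $B_{\alpha}(3d)$ only once during $[0,N]$.
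The vector $X(z)$ and the number $\delta E = \mathrm{d}H(z)\xi$ do not depend on $\nu$.
We may assume that $\dist(\xi,\R X(z)) \ge r$.
Since $\mathrm{d}H$ is preserved by the linearized flow, we may also assume that $|\delta E| \le C\theta$.

\subsection{The Crossing}
Let $e = p/|p|$, and use coordinates $x = r(\alpha + se + y)$ with $y \in e^{\perp}$.
By \eqref{eq:position}, the orbit starts at $(s_{0},y_{0})$ with $-11d \le s_{0} \le -9d$ and $|y_{0}| \le d$.
We follow it up to $s_{1} = 4d$.
In these coordinates the potential is $v = \tilde{v} + \sigma h$, where $h = \chi\nu$ and all derivatives of $\tilde{v}$ are $O(r)$.
Nearby orbits of energy $E$ are graphs $y(s)$ that solve
\begin{equation}
  \label{eq:graph}
  y'' = -\frac{(1 + |y'|^{2})(\nabla_{y}v - y'\,\partial_{s}v)}{2(E - v)}.
\end{equation}
As $|p|^{2} \ge r^{1/2}/4$, the denominator is $|p|^{2}(1 + O(r^{1/2}))$.
So the right-hand side is $O(r^{1/2})$, along with its derivatives in $(y,y')$.
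Its derivative with respect to $\nu$, in a direction that we again call $\nu$, is
\begin{equation*}
  -\frac{\sigma}{|p|^{2}}\Bigl[(1 + |y'|^{2})(\nabla_{y}h - y'\,\partial_{s}h) + O(r^{1/2})\Bigr],
\end{equation*}
also with derivatives in $(y,y')$.
A derivative in $E$ costs a factor $O(r^{-1/2})$.

Subtract a multiple of $X(z)$ from $\xi$ to obtain a vector $(\delta q,\delta p)$ with $\delta q \perp e$.
It varies the initial data $(y,y')$ of \eqref{eq:graph} by $\Delta = (\delta q/r,\ \delta p_{\perp}/|p|)$, and the energy by $\delta E = |p|\,e\cdot\delta p + \nabla V\cdot\delta q$.
Thus $r \le |(\delta q,\delta p)| \le C|\Delta| + C\theta r^{-1/4}$, and so $|\Delta| \ge cr$.
Let $\mathsf{Y}(\nu) = (y,y')(s_{1})$ be the exit data, and let $|\Delta|\,\mathsf{Z}(\nu)$ be its variation in the direction $(\Delta,\delta E)$.
Let $j(s)$ be the affine function with $(j,j')(s_{0}) = \Delta/|\Delta|$.
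The variational equations of \eqref{eq:graph} give, uniformly in the unit ball,
\begin{equation}
  \label{eq:linearization}
  \frac{|p|^{2}}{\sigma}\,D_{\nu}(\mathsf{Y},\mathsf{Z}) = \Lambda + O(r^{1/2}),
\end{equation}
where the contribution of $\delta E$ is $O(\theta r^{-3/2})$ and has been absorbed in the error.
The linear map $\Lambda = (\Lambda_{1},\Lambda_{2})$ is given by the following integrals along $y = y_{0}$:
\begin{equation*}
  \Lambda_{1}\nu = -\int_{s_{0}}^{s_{1}}\binom{s_{1}-s}{1}\nabla_{y}h\dd s,
  \qquad
  \Lambda_{2}\nu = -\int_{s_{0}}^{s_{1}}\binom{s_{1}-s}{1}\bigl(\nabla_{y}^{2}h\,j - j'\,\partial_{s}h\bigr)\dd s.
\end{equation*}

Let us show that $\Lambda$ is onto $\R^{2(d-1)} \times \R^{2(d-1)}$.
For $\nu = (y - y_{0})\cdot g(s)$ with $g$ affine, we have $\nabla_{y}h = \chi g$ on the line.
Since $\chi \ge 0$ is positive on a segment of this line, $\Lambda_{1}$ is onto.
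Next let $\nu = \frac{1}{2}(y - y_{0})\cdot A(s)(y - y_{0})$ with $A(s)$ symmetric and of degree at most two.
Then $\Lambda_{1}\nu = 0$, and on the line $\partial_{s}h = 0$ and $\nabla_{y}^{2}h = \chi A$.
If $\Lambda_{2}$ were not onto on these polynomials, there would be a nonzero affine function $i(s)$ with $\int\chi\,i\cdot Aj\dd s = 0$ for all $A$.
But $A = ij^{T} + ji^{T}$ gives $\int\chi\,(|i|^{2}|j|^{2} + (i\cdot j)^{2})\dd s > 0$.

The parameters $(e, s_{0}, y_{0}, \Delta/|\Delta|)$ range over a compact set, and so $\Lambda$ has a uniformly bounded right inverse.
Adjoining to $|p|^{2}\sigma^{-1}(\mathsf{Y},\mathsf{Z})$ the orthogonal projection of $\nu$ onto $\ker\Lambda$, we obtain by \eqref{eq:linearization} a uniformly bi-Lipschitz map of the unit ball.
Consequently, \emph{the random vector $|p|^{2}\sigma^{-1}(\mathsf{Y},\mathsf{Z})$ has a bounded density, supported in a set of bounded diameter.}

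\subsection{The Rest of the Orbit}
The exit point $\zeta$ lies outside the bump, and so is a function $\zeta(\mathsf{Y},E)$ that does not otherwise depend on $\nu$.
It is reached at a time $\tau \le 1$, at which
\begin{equation*}
  D\varphi_{\tau}(z)\xi \equiv |\Delta|\,D_{\mathsf{Y}}\zeta\,\mathsf{Z} + \delta E\,\partial_{E}\zeta \pmod{X}.
\end{equation*}
On our event the orbit is governed by $\tilde{\varphi}$ from then on, and so $D\tilde{\varphi}_{N}(\zeta)D\varphi_{\tau}(z)\xi$ has length at most $C\theta$.
Projecting orthogonally to the vector field at $\tilde{\varphi}_{N}\zeta$, we obtain
\begin{equation}
  \label{eq:slab}
  \bigl|\, |\Delta|\,\mathsf{M}\mathsf{Z} + \mathsf{b} \,\bigr| \le C\theta.
\end{equation}
Here $\mathsf{M}$ and $\mathsf{b}$ are the projections of $D\tilde{\varphi}_{N}(\zeta)D_{\mathsf{Y}}\zeta$ and $\delta E\,D\tilde{\varphi}_{N}(\zeta)\partial_{E}\zeta$; both depend on $\nu$ only through $\mathsf{Y}$.

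For a unit vector $u \in e^{\perp}$, the vectors $D_{\mathsf{Y}}\zeta\,(u,0)$ and $D_{\mathsf{Y}}\zeta\,(0,u)$ are tangent to the energy surface, and their symplectic product has absolute value $r|p|(1 + o(1))$.
This product is preserved by the flow, and is unchanged by adding multiples of the Hamiltonian vector field.
Hence $\norm{\mathsf{M}} \ge c(r|p|)^{1/2} \ge cr$.
For each value of $\mathsf{Y}$, the inequality~\eqref{eq:slab} therefore confines $\mathsf{Z}$ to a slab of width $C\theta/r^{2}$.
By the density bound and Fubini's theorem, its probability is at most $C\theta/(\sigma r^{2})$.
This is less than $\theta^{1/2}$ because $\sigma r^{2} = \hbar^{o(1)}$.

\end{document}
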